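\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\e{\varepsilon}
\def\pa{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cQ{\mathcal Q}
\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}
\def\Mod{{\rm Mod}}

\begin{document}

\title{Stable log-log blowup for the Davey--Stewartson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the focusing elliptic-elliptic Davey--Stewartson system has an open set of $H^1$ data whose solutions blow up with the sharp log-log law and concentrate exactly the mass of the ground state. This confirms a prediction of Papanicolaou, Sulem, Sulem and Wang for weak coupling with the mean flow, and for arbitrarily strong coupling when the mean flow equation is sufficiently anisotropic. For the other parameters, we reduce the problem to two qualitative conditions on the linearized operator.

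The mean flow creates a potential of critical decay, for which the spectral property of Merle--Rapha\"el is false. We replace that property by monotonicity formulas with Carleman weights, and by a commutator obtained by duality from a linear Liouville property. No numerical input is used.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and background}
Packets of gravity-capillary waves on water of finite depth are described by the Davey--Stewartson system \cite{DS,DR}. In the focusing elliptic-elliptic regime it reads
\begin{equation}\tag{DS}\label{DS}
i\pa_tu+\Delta u+|u|^2u=u\,\pa_1\varphi,\qquad (\pa_1^2+\nu\pa_2^2)\varphi=-\kappa\,\pa_1|u|^2,\qquad x\in\RR^2,
\end{equation}
with coupling $\kappa\in\RR$ and anisotropy $\nu>0$. Eliminating the mean flow $\varphi$ gives
\begin{equation}\label{NLS}
i\pa_tu+\Delta u+(K|u|^2)u=0,
\end{equation}
where $K$ is the Fourier multiplier with symbol $\sigma(\xi)=1+\kappa\xi_1^2/(\xi_1^2+\nu\xi_2^2)$. We allow any \emph{admissible} symbol: real, even, homogeneous of degree zero, and smooth on the unit circle.

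Equation \eqref{NLS} is mass-critical. It is locally well posed in $H^1$, its solutions continue as long as they stay bounded in $H^1$, and they conserve the mass and the energy
\[E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^2K|u|^2 .\]
This is due to Ghidaglia--Saut \cite{GS}, whose argument applies to every admissible symbol. They also showed that negative energy and finite variance force blowup. Ground states of \eqref{DS} were constructed in \cite{Ci,PSSW}. They are the positive solutions of
\begin{equation}\label{GS}
\Delta Q-Q+(KQ^2)Q=0
\end{equation}
that optimize the inequality $\int|f|^2K|f|^2\le C\|f\|_2^2\|\nabla f\|_2^2$. Below their mass solutions scatter \cite{Ro}, and blowup solutions concentrate at least that mass \cite{Ri}.

In 1994, Papanicolaou--Sulem--Sulem--Wang \cite{PSSW} predicted, from asymptotic and numerical analysis, that collapse in \eqref{DS} follows the log-log scenario of the cubic NLS, with the anisotropic ground state as profile. To our knowledge this has not been proved for any $\kappa\neq0$. The available information on blowup rates consists of the scaling lower bound $(T-t)^{-1/2}$ and of pseudo-conformal examples with rate $(T-t)^{-1}$, see \cite{Ri}.

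\medskip
\noindent\textit{Log-log blowup and the spectral property.}
For the mass-critical NLS, stable log-log blowup was constructed in dimension one by Perelman \cite{Pe}. It was then established for all negative energy data with mass close to that of the ground state by Merle--Rapha\"el \cite{MR1,MR2,MR3}. Their analysis rests on the \emph{spectral property}: the quadratic form in the virial identity is coercive up to finitely many explicit directions. In dimension two this was checked with numerical help \cite{FMR}. Log-log upper bounds are known for some equations with nonlocal dispersion \cite{La,KKP}. Kwak--Kwon \cite{KK} recently obtained an averaged log-log bound for radial NLS solutions of any mass.

The spectral property fails for \eqref{DS} at every $\kappa\ne0$, however small. Indeed, away from the origin $K$ has a kernel $\Omega(\vartheta)r^{-2}$, with $\Omega\neq0$ of mean zero. Hence $V_0=KQ^2$ behaves like $\|Q\|_2^2\,\Omega r^{-2}$ at infinity. On imaginary perturbations the virial form is
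\[\int|\nabla f|^2+\tfrac12(y\cdot\nabla V_0)f^2 .\]
The operator $-\pa_\vartheta^2-\|Q\|_2^2\Omega$ has a negative eigenvalue, because constants have zero energy and are not eigenfunctions. Multiplying its eigenfunction by distant, slowly varying bumps in $\log r$, one obtains infinitely many negative directions with disjoint supports. The same test functions show that the operator $L_-$ below has infinitely many eigenvalues in $(0,1)$.

\subsection{Main results}
Let $Q\in H^1$ be a positive even solution of \eqref{GS}, and set
\[L_-=-\Delta+1-V_0,\qquad L_+f=L_-f-2QK(Qf).\]
We consider two conditions.
\begin{itemize}
\item[(H1)] $L_+$ has Morse index one, and $\ker L_+={\rm span}\{\pa_1Q,\pa_2Q\}$.
\item[(H2)] There is $m_0\in(0,1)$ such that, for every $\omega>0$, the system
\begin{equation}\label{eig}
L_+f=-\omega g,\qquad L_-g=-\omega f
\end{equation}
has no nonzero solution with $e^{m_0|y|}f,\ e^{m_0|y|}g\in L^2$.
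\end{itemize}
Condition (H2) allows infinitely many internal modes. It only excludes eigenfunctions that decay almost as fast as $Q$.

\begin{theorem}[Stable log-log blowup]\label{thm1}
Let $\sigma$ be admissible and let $Q$ satisfy {\rm (H1)--(H2)}. There is an open set $\mathcal O\subset H^1(\RR^2)$, with $Q$ in its closure, such that every solution of \eqref{NLS} with data in $\mathcal O$ blows up at a finite time $T$ and has the following properties.
\begin{enumerate}
\item There are parameters $\lambda(t),\gamma(t),x(t)$ such that $x(t)\to x_T$ and
\[\lambda(t)e^{-i\gamma(t)}u(t,x(t)+\lambda(t)\,\cdot\,)\to Q\quad\text{in }\dot H^1\cap L^2_{\rm loc}\quad\text{as }t\to T.\]
\item The sharp log-log law holds:
\[\|\nabla u(t)\|_2=\frac{\|\nabla Q\|_2+o(1)}{\lambda(t)},\qquad \lambda(t)=(1+o(1))\sqrt{\frac{2\pi(T-t)}{\log|\log(T-t)|}} .\]
\item The mass that concentrates is exactly that of $Q$:
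\[\lim_{R\to0}\ \limsup_{t\to T}\Big|\int_{|x-x_T|<R}|u(t)|^2-\|Q\|_2^2\Big|=0 .\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Verification of the spectral conditions]\label{thm2}
For every $A>0$ there is $\epsilon_A>0$ with the following property. If $\sigma$ is admissible and
\[\|\sigma\|_{W^{1,1}(\mathbb S^1)}\le A,\qquad \|\sigma-1\|_{L^1(\mathbb S^1)}\le\epsilon_A,\]
then \eqref{GS} has a positive even solution $Q$ satisfying {\rm (H1)--(H2)}. Every ground state is a translate of $Q$.
\end{theorem}

On the circle, $\xi_1^2/(\xi_1^2+\nu\xi_2^2)$ takes values in $[0,1]$, has total variation $4$, and has mean $(1+\sqrt\nu)^{-1}$. We apply Theorem \ref{thm2} to the symbol of \eqref{DS} in cases (i) and (iii) below. In case (ii) we apply it to $\sigma/(1+\kappa)$, which amounts to multiplying $u$ by a constant. This gives the following result.

\begin{theorem}[Log-log blowup for Davey--Stewartson]\label{thm3}
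There are $\kappa_0,\nu_0>0$ and a finite function $\nu_1(\kappa)$ such that the conclusions of Theorem \ref{thm1} hold for \eqref{DS} in each of the following cases:
\begin{itemize}
\item[(i)] $|\kappa|\le\kappa_0$, and $\nu>0$ is arbitrary;
\item[(ii)] $\kappa\ge0$ is arbitrary, and $0<\nu\le\nu_0$;
\item[(iii)] $\kappa\in\RR$ is arbitrary, and $\nu\ge\nu_1(\kappa)$.
\end{itemize}
\end{theorem}

\noindent\textit{Comments on the results.}

\smallskip
\noindent\textit{1. Monotonicity formulas with Carleman weights.}
We decompose the solution around an almost self-similar profile $Q_b$, where $b\approx-\lambda\lambda_t$, as in \cite{Pe,MR1,MR2}. The law for $b$ comes from a family of functionals, each the sum of the energy, a localized virial, and $\mu$ times a localized mass. A weighted energy with truncated mass term is used for a linear problem in \cite{Li}. Here the virial weight grows exponentially and is convexified, as in the commutator proofs of Carleman estimates \cite{FH,EKPV}. Taking $\mu<1$ and $\mu>1$ gives the two halves of the law $b_s\approx-e^{-\pi/b}$. In particular, the sharp constant is found without computing the radiative tail of the profile.

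\smallskip
\noindent\textit{2. Linear Liouville property and duality.}
The choice $\mu=1$ damps the remainder, up to a compact error. Condition (H2) says that the linearized flow has no strongly localized invariant states, a linear Liouville property in the sense of Martel--Merle \cite{MM}. By convex separation we turn it into a finite rank commutator that absorbs the error. This is a quadratic form of the known duality between invariant measures and auxiliary functions, see \cite{TGD}.

\smallskip
\noindent\textit{3. The local case.}
For $K=1$, condition (H2) follows from \cite[Theorem 1.1]{Li}, which relies on the numerically checked spectral property. Embedded eigenvalues of NLS are also excluded in \cite{CGP} in dimension one, and in \cite{Ki} away from the threshold. To avoid numerics we give a short direct proof of what we need, by a sign argument in the spirit of \cite{CGP}.

\smallskip
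\noindent\textit{4. What remains open.}
The constants $\kappa_0,\nu_0,\nu_1$ are not explicit. For intermediate parameters such as $\kappa=\nu=1$ we do not verify (H1)--(H2), so our result is conditional there. We also do not classify all negative energy solutions near the ground state.

\subsection{Structure of the paper}
Section \ref{sec2} contains the linear theory, the modulation estimates and the properties of the weights. Theorem \ref{thm1} is proved in Section \ref{sec3}. The weights are constructed in Appendix \ref{appA}, and Theorem \ref{thm2} is proved in Appendix \ref{appB}.

\subsection{Notations}
\begin{itemize}
\item $r=|y|$, $\Lambda=1+y\cdot\nabla$, $w=w_1+iw_2$, and $(f,g)={\rm Re}\int f\bar g$. The angular gradient is $\nabla_\perp$. The momentum density is $p(f)={\rm Im}(\bar f\nabla f)$, with radial component $p_r(f)$.
\item $\cY^k_q=e^{-q\la y\ra}H^k(\RR^2)$. We write $A\sim B$ for $A\lesssim B\lesssim A$.
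\item $\theta$ is a smooth nonincreasing cutoff, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. For small $b>0$ we put
\[\rho=br,\quad\theta_b=\theta(\rho),\quad\chi=\theta(b^{1/2}r),\quad\delta=\delta(b)=e^{-b^{-1/4}},\quad\|f\|_*^2=\int|\nabla f|^2+\la\rho\ra^{-2}|f|^2 .\]
\item Statements involving $b$ are meant for $b$ small enough, and $o(1)$ then refers to $b\to0$. By $b^{-C}$ we denote some fixed power of $1/b$; note that $b^{-C}\delta^c\to0$ for all $c>0$. We write $O(\delta^\infty)$ for a quantity that is $O(\delta^N)$ for all $N$, such as $b^{-C}e^{-cb^{-1/2}}$.
\end{itemize}

\section{Preliminary spectral properties}\label{sec2}

In Sections \ref{sec2} and \ref{sec3}, $\sigma$ is fixed and $Q$ satisfies (H1)--(H2).

The operator $K$ is real, symmetric, bounded on $L^p$ for $1<p<\infty$, and commutes with translations and dilations. For these $p$ and $j\ge0$,
\begin{equation}\label{Kdecay}
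\|\nabla^jKh\|_{L^p(B(y,1))}\lesssim\la y\ra^{-2-j}\|\la\cdot\ra^{4+j}h\|_{W^{j,p}}.
\end{equation}
To see this, split $h$ smoothly at distance $\sim\la y\ra/2$ from $y$. Use $L^p$ boundedness for the near part and the kernel bound for the far part.

We also recall the local conservation laws. If $z_s=i(\Delta+U)z$ with $U$ real, and $Y=Y(r)$, then $\pa_s|z|^2=-2\,{\rm div}\,p(z)$ and
\begin{equation}\label{Mor}
\frac d{ds}\int Yp_r(z)=\int2Y'|\pa_rz|^2+\frac{2Y}r|\nabla_\perp z|^2+\Big(Y\pa_rU-\frac12\Delta\big(Y'+\tfrac Yr\big)\Big)|z|^2 .
\end{equation}
For $H^1$ solutions and compactly supported weights they follow by the usual regularization.

\subsection{Linearization around the ground state}

By elliptic regularity, $Q$ and $V_0$ belong to $H^\infty$. The comparison principle then gives
\begin{equation}\label{Qdecay}
Q\in\cY^k_q\quad(q<1,\ k\ge0),\qquad Q\gtrsim_q e^{-qr}\quad(q>1).
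\end{equation}
For $0<q<1$, the map $L_+:\cY_q^{k+2}\to\cY^k_q$ is a compact perturbation of the isomorphism $1-\Delta$. By (H1) it is invertible on even functions. Let $\eta=L_+^{-1}(r^2Q)$. We have
\begin{equation}\label{alg}
L_-Q=0,\quad L_-(yQ)=-2\nabla Q,\quad L_-(r^2Q)=-4\Lambda Q,\quad L_+\nabla Q=0,\quad L_+\Lambda Q=-2Q,
\end{equation}
and hence $(Q,\eta)=\frac12\|rQ\|_2^2$. Put
\[\cH w=L_+w_1+iL_-w_2,\qquad\cL=-i\cH,\qquad\cL^*h=\cH(ih),\]
so that the linearized flow is $w_s=\cL w$. Let
\[\cZ'=\{Q,\,y_1Q,\,y_2Q,\,r^2Q,\,i\Lambda Q,\,i\eta\},\qquad\cZ=\cZ'\cup\{i\pa_1Q,\,i\pa_2Q\}.\]
Define $|w|_\cZ=\sum_{h\in\cZ}|(w,h)|$, similarly $|w|_{\cZ'}$, and $\Sigma=\{w\in H^1:|w|_\cZ=0\}$. By \eqref{alg}, $\cL^*$ acts nilpotently on the span of $\cZ$. In particular $f+ig\in\Sigma$ for every real $L^2$ solution of \eqref{eig}.

The next lemma is Weinstein's argument \cite{We2}, and uses only (H1).

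\begin{lemma}[Coercivity of the energy]\label{lemcoer}
We have $L_-\ge0$, $L_+\ge0$ on $Q^\perp$, and
\[(\cH w,w)\ge c\|w\|_{H^1}^2-C|w|_{\cZ'}^2\quad\text{for some }c\in(0,1).\]
\end{lemma}

\begin{proof}
Since $Q>0$, $L_-$ is nonnegative with kernel $\RR Q$. Suppose $f\perp Q$ and $(L_+f,f)<0$. By (H1), $L_+\ge0$ on $(L_+f)^\perp$. This space contains $\Lambda Q$, and $(L_+\Lambda Q,\Lambda Q)=0$. So $L_+\Lambda Q=-2Q$ is orthogonal both to this space and to $f$, which is absurd.

Thus $L_+\ge0$ on $Q^\perp$. A null vector satisfies $L_+f\in\RR Q$, so it lies in the span of $\Lambda Q$ and $\nabla Q$. These directions and $iQ$ are removed by orthogonality to $r^2Q$, $yQ$ and $i\eta$. The lemma follows because $(\cH w,w)-\|w\|_{H^1}^2$ is a compact form on $H^1$.
\end{proof}

\begin{proposition}[Finite rank commutator]\label{propcomm}
Let $\cY=\cY^1_{m_0}$. For every $\varsigma>0$ there are finitely many $h_j\in C_c^\infty$ and $a_j\in\RR$ such that, for all $w\in\cY$,
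\begin{equation}\label{comm}
2\sum_ja_j(w,h_j)(w,\cL^*h_j)\ge\|w\|_2^2-\varsigma\|w\|_\cY^2-C|w|_\cZ^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the set of nonnegative operators of trace at most $1$ on the real Hilbert space $\cY\cap\Sigma$. It is convex and weak-$*$ compact. For $\Gamma=\sum_nw_n\otimes w_n\in\mathcal S$ and $h\in C_c^\infty$ put
\[t_0(\Gamma)=\sum_n\|w_n\|_2^2,\qquad t_h(\Gamma)=2\sum_n(w_n,h)(w_n,\cL^*h).\]
These are traces against compact forms on $\cY$, so they are weak-$*$ continuous.

\smallskip
\noindent\underline{1. Linear Liouville property.} We claim that $\Gamma=0$ if $t_h(\Gamma)=0$ for all $h$.

Regard $\Gamma$ as the compact operator $h\mapsto\sum(w_n,h)w_n$ from $H^{-1}$ to $\cY\cap\Sigma$. By polarization and density, $\cL\Gamma h=-\Gamma\cL^*h$ for $h\in H^1$. Hence $Sw=\Gamma(iw)$ satisfies
\begin{equation}\label{LS}
\cL Sw=\Gamma\cH w=S\cL w,\qquad w\in H^1 .
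\end{equation}
Equip $\Sigma$ with the inner product $(\cH\cdot,\cdot)$, using Lemma \ref{lemcoer}. By \eqref{LS},
\[(\cH Sw,w)=(i\Gamma\cH w,w)=-(\cH w,Sw),\]
so $S$ is a compact skew-adjoint operator on $\Sigma$. Suppose $\Gamma\neq0$. Then $S\ne0$ on $\Sigma$, since $(\cL Sw,\cH w)=\sum(w_n,\cH w)^2$ is positive for $w=w_n\neq0$. So for some $c>0$ the space $N=\ker(S^2+c)$ is nontrivial and finite dimensional, and $N=SN\subset\cY\cap\Sigma$.

By \eqref{LS}, $\cL$ maps $N$ into $\Sigma$ and commutes with $S$, so $\cL N\subset N$. On $N$ it is injective and skew-adjoint. Thus $\cL^2w=-\omega^2w$ for some $\omega>0$ and some nonzero $w\in N$. Replacing $w$ by $\cL w$ if necessary, we may assume $w_1\neq0$. Then $f=w_1$ and $g=-\omega^{-1}L_+w_1$ belong to $\cY$ and solve \eqref{eig}. This contradicts (H2).

\smallskip
\noindent\underline{2. Separation.} By Step 1 and compactness, there are $h_1,\dots,h_J$ such that the $t_{h_j}$ have no common zero on $\{t_0\ge\varsigma\}$. The image of $\mathcal S$ under $(t_0,t_{h_1},\dots,t_{h_J})$ is then a compact convex set which contains $0$ and misses the half-line $[\varsigma,\infty)\times\{0\}$. Separate these two sets strictly. The coefficient of $t_0$ cannot vanish, and after normalizing it we obtain $t_0-\sum a_jt_{h_j}\le\varsigma$ on $\mathcal S$.

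Taking $\Gamma=w\otimes w$ gives \eqref{comm} on $\cY\cap\Sigma$. A general $w$ differs from an element of this space by $O(|w|_\cZ)$ in $\cY$. So \eqref{comm} holds for all $w$ with $2\varsigma$ in place of $\varsigma$.
\end{proof}

\subsection{Linearization around the self-similar profile}

A crude profile is enough for us. Let $U_b=\chi\rho^2/4$.

\begin{lemma}[Profile]\label{lemprof}
For small $b>0$ there is a real even function $P=P_b$, of class $C^1$ in $b$, which solves $(-\Delta+1-U_b)P=(KP^2)P$. In each space $\cY^k_q$ with $q<1$,
\[P=Q+\tfrac{b^2}4\eta+O(b^3),\qquad\pa_bP=O(b).\]
Set
\[V=KP^2,\qquad\Psi=(\tfrac{\rho^2}4-U_b)P,\qquad Q_b=e^{-ibr^2/4}P,\]
\[d(b)=\int\theta_b\,y\cdot p(Q_b),\qquad I(b)=\int|\nabla P|^2+\big(1-U_b-\tfrac12V\big)P^2 .\]
Then $|V|+\la y\ra|\nabla V|+b^{-2}|V-V_0|\lesssim\la y\ra^{-2}$. Moreover, with $c_Q=\frac14\|rQ\|_2^2$,
\begin{equation}\label{prof}
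\|P\|_2^2=\|Q\|_2^2+c_Qb^2+O(b^3),\quad E(Q_b)=O(\delta^\infty),\quad I(b)=I(0)+\int_0^bd+O(\delta^\infty).
\end{equation}
\end{lemma}

\begin{proof}
We have $\|U_b\|_{W^{k,\infty}}\lesssim b$ and $\|U_bQ\|_{\cY^k_q}\lesssim b^2$. So the implicit function theorem in the even part of $\cY^{k+2}_q$ gives $P$ and its expansion. The bound on $\pa_bP$ follows by differentiating the equation, since $\pa_bU_b$ and its derivatives are $O(b\la r\ra^2)$. The bounds on $V$ follow from \eqref{Kdecay}.

The function $\Psi$ is supported in $r\ge b^{-1/2}$, so it is $O(\delta^\infty)$ in each $\cY_q^k$. Testing the equation with $\Lambda P$ gives $2E(Q_b)=-(\Psi,\Lambda P)$. Finally, both $I'(b)=-\int\pa_bU_bP^2$ and $d(b)$ equal $-\frac b2\|rP\|_2^2+O(\delta^\infty)$.
\end{proof}

For a solution $u$ of \eqref{NLS} we write
\[u(t,x)=\frac{e^{i\gamma}}\lambda v\Big(s,\frac{x-x(t)}\lambda\Big),\quad\frac{ds}{dt}=\frac1{\lambda^2},\quad v=Q_b+\e,\quad w=e^{ibr^2/4}\e,\quad n=|v|^2 .\]
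We call $u$ \emph{trapped} on a time interval if there are continuous parameters $\lambda,\gamma,x,b$ such that
\begin{gather}
(w,r^2Q)=(w,i\eta)=0,\qquad\int\theta_b\,y\,n=0,\qquad\int\theta_b\,y\cdot p(v)=d(b),\label{ortho}\\
0<b<b_*,\qquad\|\e\|_*<\delta(b),\qquad\|\e\|_2<\alpha,\qquad|E(v)|=\lambda^2|E(u)|<e^{-10/b}.\label{boot}
\end{gather}
The small constants $\alpha$ and $b_*$ will be chosen in this order. The last two conditions in \eqref{ortho} are nonlinear; they produce exact cancellations in Proposition \ref{propmono}. By the Gagliardo--Nirenberg inequality,
\begin{equation}\label{GN}
\||w|^2\|_4\lesssim\|\e\|_*^{3/2},\qquad\|n-P^2\|_4\lesssim\|\e\|_* .
\end{equation}

Put $\ell=\lambda_s/\lambda+b$, $\tilde\gamma=\gamma_s-1$, $\tau=x_s/\lambda$, and $\Mod=|\ell|+|\tilde\gamma|+|\tau|+|b_s|$. The equations are
\begin{align}
v_s&=i(\Delta-1+Kn)v-b\Lambda v+\ell\Lambda v+\tau\cdot\nabla v-i\tilde\gamma v,\label{veq}\\
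w_s&=i(\Delta-1+\tfrac{\rho^2}4+V)w+iw\,K(n-P^2)+\cA w+F,\label{weq}
\end{align}
where
\begin{align*}
\cA&=\tfrac i4b_sr^2-i\tilde\gamma+\ell(\Lambda-\tfrac i2br^2)+\tau\cdot(\nabla-\tfrac i2by),\\
F&=2iPK(Pw_1)+iPK|w|^2+i\Psi+\cA P-b_s\pa_bP .
\end{align*}

\begin{lemma}[Modulation]\label{lemmod}
If $\|\e\|_*\le\delta$, the Jacobian of \eqref{ortho} with respect to the rescaled parameters has a uniformly bounded inverse. Along a trapped solution the parameters are $C^1$. With $\Pi=\int\theta_b\,p(v)$ and $\cE=b\|\e\|_*+\delta^{20}$, we have
\begin{equation}\label{mod}
|w|_{\cZ'}\lesssim\cE,\qquad|w|_\cZ+\Mod\lesssim|\Pi|+\cE\lesssim\delta .
\end{equation}
For each fixed $h\in C_c^\infty$,
\begin{equation}\label{test}
\tfrac d{ds}(w,h)=(w,\cL^*h)+O(|\Pi|+\cE).
\end{equation}
\end{lemma}

\begin{proof}
Up to a constant factor, each scalar condition in \eqref{ortho} has the form $(w,h_b)+q_b(w)=0$. Here $h_b=h+O(b)$ and $\pa_bh_b=O(1)$ in $\cY^2_{1/2}$, with $h$ one of $r^2Q$, $i\eta$, $y_jQ$, $i\Lambda Q$. The form $q_b$ is an integral of $|w|^2$ and $p(w)$ against smooth coefficients of size $b^{-C}$, supported in $\rho\le4$.

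Up to signs and to $o(1)$, the Jacobian is the matrix that pairs these $h$ with $\Lambda Q$, $iQ$, $\pa_jQ$, $\frac i4r^2Q$. This matrix is triangular, with diagonal entries
\[-\|rQ\|_2^2,\qquad\tfrac12\|rQ\|_2^2,\qquad-\tfrac12\|Q\|_2^2,\qquad-\tfrac14\|rQ\|_2^2 .\]
In the original variables the parameters enter \eqref{ortho} only through smooth weights. The local conservation laws and the implicit function theorem then show that they are $C^1$ in time.

The conditions give $|(w,h)|\lesssim\cE$ for the above $h$. Since $E'(Q)=-Q$,
\[E(v)-E(Q_b)=-(w,Q)+O(\cE),\]
so $|(w,Q)|\lesssim\cE$ by \eqref{prof} and \eqref{boot}. Similarly $\Pi=-2(w,i\nabla Q)+O(\cE)$. This proves the bounds on $|w|_{\cZ'}$, $|w|_\cZ$ and $\Pi$.

For any fixed $h\in\cY^2_{1/2}$, equations \eqref{weq} and \eqref{GN} give
\[\tfrac d{ds}(w,h)=(w,\cL^*h)+\big(\ell\Lambda Q-i\tilde\gamma Q+\tau\cdot\nabla Q+\tfrac i4b_sr^2Q,\,h\big)+O(\cE+b\,\Mod).\]
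The same formula holds for the derivative of $(w,h_b)+q_b(w)$, because the local laws give $|\frac d{ds}q_b(w)|\lesssim b^{-C}\delta\,(\cE+\Mod)$. That derivative vanishes, and $\cL^*h$ is in the span of $\cZ$. Inverting the matrix above, we get $\Mod\lesssim|w|_\cZ+\cE$. This proves \eqref{mod}, and \eqref{test} follows.
\end{proof}

\subsection{Carleman weights}

Let $W(r)$ and $G(\rho)$ be given, and put $Y=rW$. For $f\in H^1$ and $z=e^{ibr^2/4}f$, define
\begin{align*}
\cQ_W(f)&=\int2Y'|\pa_rz|^2+2W|\nabla_\perp z|^2-2G'(\rho)p_r(z)+\Big(Y\pa_r\big(\tfrac{\rho^2}4+V\big)-\tfrac12\Delta(Y'+W)\Big)|z|^2,\\
\cD(f)&=\int W\big(\la r\ra^{-1}+b\big)\big(|\nabla f|^2+\la\rho\ra^{-2}|f|^2\big).
\end{align*}

\begin{lemma}[Weights]\label{lemW}
Let $m>0$ and $m^2<\mu\le2$. There are constants $a\in(\pi m^2,\pi\mu)$, $L\ge4$, $r_0>0$, a smooth function $G$ vanishing near $0$, and for small $b$ a smooth radial weight $W>0$, with the following properties. Write $W_0=W(0)$.
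\begin{enumerate}
\item $W_0=e^{-(a+o(1))/b}$, and $W\sim W_0e^{2mr}\la r\ra^{-3}$ for $r\le4b^{-1/2}$. For $r\le r'$,
\[W(r)\lesssim W(r')\lesssim e^{2m(r'-r)}W(r).\]
Also $|\nabla^jW|+b^2|\nabla^j\pa_bW|\lesssim_jW$, and $W\sim1$ on $\{\rho\ge3\}\cup{\rm supp}\,G$.
\item For $\rho\ge L$ we have $W=1$ and $G=\frac{\rho^2}2-\mu+\rho^{-2}$. Everywhere,
\[\mu+G-\tfrac{\rho^2}4(1+W^2)\gtrsim\la\rho\ra^{-2}.\]
\item For all $f\in H^1$,
\begin{equation}\label{Carl}
\cQ_W(f)\ge c\,\cD(f)+\frac12\int_{\rho\ge L}|\nabla f|^2-CW_0\int_{r\le r_0}|f|^2 .
\end{equation}
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{appA}. By (2), for $\rho\ge L$ the integrand of $\cQ_W$ equals
\begin{equation}\label{far}
2|\nabla f|^2+4\rho^{-3}p_r(f)+(2\rho^{-2}+r\pa_rV)|f|^2 .
\end{equation}
So this integrand is everywhere bounded by $b^{-C}$ times that of $\cD$. By (1), $\cD(f)\gtrsim W_0\|f\|_*^2$.

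\section{Log-log blowup by monotonicity formulas}\label{sec3}

\subsection{The law of $b$}

Take weights from Lemma \ref{lemW}. Let $\tilde W$ be either $W$ or $(1-\chi)W$. Accordingly, let $\tilde\cD$ be either $\cD$ or its part over $r\ge b^{-1/2}$. Put
\[X=b(1-\tilde W)y,\qquad g=\mu+G-\tfrac{\rho^2}2\tilde W .\]
For $\rho\ge L$ we have $X=0$ and $g=\rho^{-2}$. Define
\[\cJ_{\tilde W}=2E(v)+\int\big(X\cdot p(v)+g\,n\big)-I(0)-\int_0^bd-(\mu-1)\|Q\|_2^2 .\]

\begin{proposition}[Monotonicity]\label{propmono}
Assume $128\|\sigma\|_\infty\alpha^2\le1$. Along a trapped solution with $b$ small,
\[\frac d{ds}\cJ_{\tilde W}\le-b\,\cQ_{\tilde W}(v)-cb|\Pi|^2+\frac b8\int_{\rho\ge L}|\nabla v|^2+\delta^{1/2}\tilde\cD(v)+e^{-10/b}.\]
\end{proposition}

\begin{proof}
\underline{1. The self-similar flow.} We first omit the terms containing $\ell,\tau,\tilde\gamma,b_s$. Then $z=e^{ibr^2/4}v$ solves $z_s=i(\Delta-1+\frac{\rho^2}4+Kn)z$. The density of $\cJ_{\tilde W}$ is
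\begin{equation}\label{lens}
\Big[|\nabla z|^2+\big(\mu-\tfrac{\rho^2}4\big)n-\tfrac12nKn\Big]-br\tilde Wp_r(z)+Gn .
\end{equation}
The bracket is the density of a conserved quantity. So by \eqref{Mor} the derivative is
\[-b\,\cQ_{\tilde W}(v)-b\mathcal R,\qquad\mathcal R=\int\tilde Wn\;y\cdot\nabla K(n-P^2).\]
Split $n=n_0+n_1$ with $n_0=\theta(3\rho/L)n$. Since $K$ commutes with dilations,
\begin{equation}\label{R}
\mathcal R=-\int K(n-P^2)\,{\rm div}(\tilde Wn_0y)+\int n_1\,y\cdot\nabla K(n_0-P^2)-\int n_1Kn_1 .
\end{equation}
With $\mathcal R$ in this form, no decay of $v$ is needed. Indeed, the same identity results from $E(v)_s=-2bE(v)$ and the local laws with the compactly supported field $X$ and the bounded weight $g$.

\smallskip
\noindent\underline{2. The nonlinear terms.} We use Sobolev's inequality on unit balls, on which $W$ varies by bounded factors. It gives $\|{\rm div}(\tilde Wn_0y)\|_{4/3}\lesssim b^{-C}\tilde\cD(v)$. By \eqref{GN}, the first term in \eqref{R} is $O(b^{-C}\delta\,\tilde\cD(v))$.

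Next, $\|\la y\ra^5(n_0-P^2)\|_{W^{1,3/2}}\lesssim b^{-C}\delta$. By \eqref{Kdecay}, the second term is bounded by
\[b^{-C}\delta\int_{\rho\ge3}r^{-2}\big(|\nabla v|^2+|v|^2\big)\lesssim b^{-C}\delta\,\tilde\cD(v).\]

On the exterior $D$ of a disc, Ladyzhenskaya's inequality $\int_D|v|^4\le4\int_D|v|^2\int_D|\nabla v|^2$ holds. Its usual proof applies, since each point of $D$ is joined to infinity inside $D$ by a horizontal and by a vertical ray. As $\|v\|_{L^2(\rho\ge L)}\le2\alpha$, the third term is at most $\frac18\int_{\rho\ge L}|\nabla v|^2$ in absolute value.

\smallskip
\noindent\underline{3. The modulation terms.} By \eqref{veq}, the omitted terms contribute
\begin{multline*}
\ell\Big(4E(v)+\int(X-y\cdot\nabla X)\cdot p(v)-(y\cdot\nabla g)n\Big)-\int\big((\tau\cdot\nabla X)\cdot p(v)+(\tau\cdot\nabla g)n\big)\\
+b_s\Big(\int\big(\pa_bX\cdot p(v)+\pa_bg\,n\big)-d(b)\Big).
\end{multline*}
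Write $X=b\theta_by+b(1-\theta_b-\tilde W)y$. Consider the terms that contain the second summand, a derivative of $g$, or a derivative of $\theta_b$. Their coefficients are $O(b^{-C}W\la\rho\ra^{-2})$ and are supported in the domain of $\tilde\cD$. By \eqref{mod} the contribution is therefore
\[4\ell E(v)-b\,\tau\cdot\Pi+b_s\Big(\int\theta_b\,y\cdot p(v)-d(b)\Big)+O(b^{-C}\delta\,\tilde\cD(v)).\]
The first term is at most $e^{-10/b}$, and the third vanishes by \eqref{ortho}. Finally, differentiating the condition $\int\theta_b\,y\,n=0$ and using it once more, we find
\[\tau\int\theta_bn=2\Pi+O(b^{-C}\tilde\cD(v)).\]
Since $|\Pi|\lesssim\delta$, this gives $-b\,\tau\cdot\Pi\le-cb|\Pi|^2+b^{-C}\delta\,\tilde\cD(v)$.
\end{proof}

\begin{corollary}\label{corb}
Let $\mu\ne1$. Along a trapped solution with $b$ small, the function $\beta=\big(\cJ_W/((\mu-1)c_Q)\big)^{1/2}$ satisfies $\beta=b(1+o(1))$ and
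\[\beta_s\ge-e^{-\pi m^2/\beta}\quad\text{if }\mu<1,\qquad\qquad\beta_s\le-e^{-\pi\mu/\beta}\quad\text{if }m>1 .\]
\end{corollary}

\begin{proof}
Replacing $v$ by $Q_b$ changes $\cJ_W$ by $O(\delta)$. Since $p(P)=0$, \eqref{lens} and \eqref{prof} give $\cJ_W=(\mu-1)c_Qb^2+O(b^3)$. Next, $e^{-10/b}\ll bW_0$ because $a<2\pi$. So Proposition \ref{propmono} and \eqref{Carl} imply
\[\tfrac d{ds}\cJ_W\le-cb\,\cD(v)+CbW_0 .\]
If $\mu<1$ this gives $\beta_s\ge-CW_0$.

If $m>1$, then $\int e^{2mr}\la r\ra^{-4}Q^2=\infty$ by \eqref{Qdecay}. Since $v\to Q$ in $L^2_{\rm loc}$ as $b\to0$, it follows that $\cD(v)/W_0\to\infty$. Hence $\beta_s\le-W_0$. In both cases we conclude using $\pi m^2<a<\pi\mu$.
\end{proof}

\subsection{Damping of the remainder}

\begin{proposition}\label{propdamp}
If $\alpha$ is small, there is $a_*<\pi$ with the following property. Along a trapped solution with $b$ small, there is a $C^1$ function $\cF$ such that
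\begin{gather}
c\|\e\|_*^2-\delta^{10}\le\cF\le C\|\e\|_*^2+\delta^{10},\label{Fcoer}\\
\cF_s\le-W_0\big(cb\|\e\|_*^2-\delta^{10}\big),\qquad\text{where }W_0=e^{-(a_*+o(1))/b}.\label{Fdec}
\end{gather}
\end{proposition}

\begin{proof}
Fix $m\in(m_0,1)$ and $\mu=1$. Take the weights of Lemma \ref{lemW} and put $a_*=a$. We will use
\begin{equation}\label{Dlow}
W_0\big(\|\e\|_*^2+\|\chi w\|_\cY^2\big)\lesssim\cD(\e),\qquad W_0\cE^2\lesssim b^2\cD(\e)+W_0\delta^{40}.
\end{equation}
The functional is
\[\cF=\cF_0-C_0bW_0\cM(w),\qquad\cF_0=\cJ_{(1-\chi)W}-b\int\chi Yp_r(w),\qquad\cM(w)=\sum_ja_j(w,h_j)^2,\]
where $C_0,a_j,h_j$ are chosen in Step 2.

\smallskip
\noindent\underline{1. Derivative of $\cF_0$.} Apply Proposition \ref{propmono} with $\tilde W=(1-\chi)W$. Since $W\lesssim W_0e^{2mr}$ and $m<1$, we have $\tilde\cD(Q_b)=W_0\,O(\delta^\infty)$. So we may replace $v$ by $\e$:
\[\tfrac d{ds}\cJ_{\tilde W}\le-b\,\cQ_{\tilde W}(\e)-cb|\Pi|^2+\tfrac b4\int_{\rho\ge L}|\nabla\e|^2+o(b)\cD(\e)+W_0\,O(\delta^\infty).\]

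We differentiate $\int\chi Yp_r(w)$ using \eqref{weq}. By \eqref{Mor}, the first term of \eqref{weq} contributes exactly $\cQ_W(\e)-\cQ_{\tilde W}(\e)$. The term $iwK(n-P^2)$ contributes $O(b^{-C}\delta\,\cD(\e))$, like the first term of \eqref{R}. After an integration by parts, so do $\cA w$ and the dependence of the weights on $b$.

Since $W\sim W_0e^{2mr}\la r\ra^{-3}$ on the support of $\chi$, the source $F$ contributes at most
\[C\int_{r\le4b^{-1/2}}\la r\ra W|F|\big(|\nabla w|+|w|\big)\lesssim W_0^{1/2}\|e^{mr}F\|_2\,\cD(\e)^{1/2}.\]
By Lemma \ref{lemprof}, \eqref{GN} and \eqref{mod}, we have $\|e^{mr}F\|_2\lesssim\|\chi w\|_2+|\Pi|+\cE$.

We add these estimates and use \eqref{Carl}, \eqref{Dlow}, Young's inequality and $W_0=o(1)$. This gives constants $c_0,C_0>0$ such that
\begin{equation}\label{F0}
\tfrac d{ds}\cF_0\le-c_0b\big(\cD(\e)+|\Pi|^2\big)+C_0bW_0\|\chi w\|_2^2+W_0\delta^{20}.
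\end{equation}

\smallskip
\noindent\underline{2. The compact error.} By \eqref{Dlow} we can fix $\varsigma>0$ with $C_0\varsigma W_0\|\chi w\|_\cY^2\le\frac{c_0}2\cD(\e)$. Take $a_j,h_j$ from Proposition \ref{propcomm}. The functions $\cL^*h_j$ decay exponentially. So \eqref{test}, \eqref{mod}, and \eqref{comm} applied to $\chi w$ give
\[\tfrac d{ds}\cM(w)\ge\|\chi w\|_2^2-\varsigma\|\chi w\|_\cY^2-C(|\Pi|+\cE)\big(|\Pi|+\cE+\|\e\|_*\big).\]
After multiplication by $W_0$, the last term is $o(1)(\cD(\e)+|\Pi|^2)+O(W_0\delta^{20})$. Here we use
\[W_0|\Pi|\|\e\|_*\le W_0^{1/2}\big(|\Pi|^2+W_0\|\e\|_*^2\big).\]
Also $|(bW_0)_s\cM(w)|\lesssim b^{-C}\delta\,\cD(\e)$. Together with \eqref{F0} and \eqref{Dlow}, this proves \eqref{Fdec}.

\smallskip
\noindent\underline{3. Coercivity.} Expand $\cF$ in powers of $\e$. By \eqref{lens} and Lemma \ref{lemprof}, the terms of degree $0$ and $1$ are $O(\delta^\infty)$. The term $bW_0\cM$ and the terms of degree $3$ and $4$ are bounded by $(o(1)+C\alpha^2)\|\e\|_*^2$. What remains is
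\[\mathcal B-\int V|w|^2-2(Pw_1,K(Pw_1)),\]
where
\[\mathcal B=\int\big|\nabla\e+\tfrac i2b(1-W)y\,\e\big|^2+\Big(1+G-\tfrac{\rho^2}4(1+W^2)\Big)|\e|^2 .\]
By Lemma \ref{lemW}, $\mathcal B\sim\|\e\|_*^2$. On the support of $\chi$ its density is $(1+o(1))(|\nabla w|^2+|w|^2)$, so $\|\chi w\|_{H^1}^2\le(1+o(1))\mathcal B$.

We have $|V-\chi^2V_0|\lesssim b\la\rho\ra^{-2}$. Hence Lemma \ref{lemcoer} and \eqref{mod} give
\begin{align*}
\int V|w|^2+2(Pw_1,K(Pw_1))&=\|\chi w\|_{H^1}^2-(\cH\chi w,\chi w)+o(1)\|\e\|_*^2\\
&\le(1-c+o(1))\mathcal B+C\delta^{40}.
\end{align*}
This proves the lower bound in \eqref{Fcoer} for small $\alpha$. The upper bound follows from the same expansion.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Fix $\alpha$ as in Propositions \ref{propmono} and \ref{propdamp}. Fix parameters with
\[a_*/\pi<m_-^2<\mu_-<1<m_+^2<\mu_+\le2,\]
and let $\beta_\pm$ be the corresponding functions of Corollary \ref{corb}. Then take $b_*$ small.

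\smallskip
\noindent\underline{1. Initial data.} Let $\mathcal O$ be the set of data admitting a decomposition \eqref{ortho} with
\[0<b<b_*/2,\qquad\|\e\|_{H^1}<\delta(b)^3,\qquad|E(v)|<e^{-10/b}.\]
It is open by Lemma \ref{lemmod} and the implicit function theorem.

We have $E(Q_b)=O(\delta^\infty)$ and $\frac d{dc}E(cQ_b)|_{c=1}\to-\|Q\|_2^2$. So $E(c_bQ_b)=0$ for some $c_b=1+O(\delta^\infty)$. The function $c_bQ_b$ satisfies \eqref{ortho} up to $O(\delta^\infty)$. By Lemma \ref{lemmod} it satisfies \eqref{ortho} exactly after a change of parameters of that size. Thus $c_bQ_b\in\mathcal O$ for small $b$, and $Q\in\overline{\mathcal O}$.

\smallskip
\noindent\underline{2. The solution stays trapped.} Consider data in $\mathcal O$ and the maximal interval on which the solution is trapped. We improve each bound in \eqref{boot}.

Since $\beta_+$ decreases, $b\le\frac32b(0)$. Conservation of mass gives
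\[\|\e\|_2^2=\|u\|_2^2-\|P\|_2^2-2(w,P)\lesssim b_*^2 .\]
By \eqref{mod}, $(\log(\lambda^2e^{10/b}))_s=-2b+o(b)<0$, so $e^{10/b}|E(v)|$ does not increase.

We claim that $\cF<B:=\delta(\beta_-)^4$. Note that $B=\delta^{4+o(1)}$, so the claim holds initially by \eqref{Fcoer}. At a first time of equality, Proposition \ref{propdamp} would give $\cF_s\le-e^{-(a_*+o(1))/b}$. On the other hand $B_s\ge-e^{-\pi m_-^2/\beta_-}$ by Corollary \ref{corb}. Since $a_*<\pi m_-^2$, we would have $\cF_s<B_s$, a contradiction. Hence $\|\e\|_*\le\delta^{3/2}$.

By \eqref{mod}, on bounded intervals of $s$ all parameters have bounded derivatives, and $b$ and $\lambda$ stay away from $0$. In particular $u$ stays bounded in $H^1$ on such intervals. Therefore the solution exists and is trapped for all $s\ge0$.

\smallskip
\noindent\underline{3. The log-log law.} The inequality for $\beta_+$ shows that $b\to0$. So for large $s$, Corollary \ref{corb} applies with any choice of $m_\pm,\mu_\pm$ as above. It gives
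\[\big(\beta_-^2e^{\pi m_-^2/\beta_-}\big)_s\le\pi,\qquad\big(e^{\pi\mu_+/\beta_+}\big)_s\ge1 .\]
Thus $\pi m_-^2\le\liminf b\log s\le\limsup b\log s\le\pi\mu_+$. Letting $m_-,\mu_+\to1$, we obtain
\[b=\frac{\pi+o(1)}{\log s},\qquad\log\lambda=-(\pi+o(1))\frac s{\log s}.\]
In particular $T=\int_0^\infty\lambda^2ds$ is finite.

By \eqref{mod}, $(\lambda^2/2b)_s=-(1+o(1))\lambda^2$, so $T-t=(1+o(1))\lambda^2/2b$. It follows that
\[\log|\log(T-t)|=(1+o(1))\log s=(\pi+o(1))/b,\]
which is the law for $\lambda$. Since $\|\e\|_*\to0$, we have $v\to Q$ in $\dot H^1\cap L^2_{\rm loc}$. Finally, $(\lambda\delta/b)_s=-(1+o(1))\lambda\delta$, so
\begin{equation}\label{tail}
\int_s^\infty|x_s|\lesssim\int_s^\infty\lambda\delta\lesssim\frac{\lambda\delta}b .
\end{equation}
Hence $x(t)$ converges. This proves (1) and (2).

\smallskip
\noindent\underline{4. The concentrated mass.} Fix $t$ close to $T$, and put $R=\lambda(t)/b(t)$ and $\phi=\theta(|x-x_T|/R)$. By \eqref{tail}, $\int\phi|u(t)|^2=\|Q\|_2^2+o(1)$.

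The ratio $\lambda/b$ decreases. So at all later times $\nabla\phi$ is supported in $\{\rho\ge2\}$, where $\|\nabla u\|_{L^2}\lesssim\delta/\lambda$. By the local mass law and \eqref{tail}, the variation of $\int\phi|u|^2$ on $[t,T)$ is at most
\[CR^{-1}\int_s^\infty\lambda\delta\lesssim\delta(b(t)).\]
As $t\to T$, $R$ takes all small values, and (3) follows. \qed

\appendix

\section{Construction of the weights}\label{appA}

\begin{proof}[Proof of Lemma \ref{lemW}]
\underline{1. The growth rate.} Fix $\varkappa\in(m^2/\mu,1)$. The function $(m^2-\varkappa\rho^2/4)_+^{1/2}$ vanishes before $\rho=2\sqrt\mu$, and twice its integral over $\rho>0$ is $\pi m^2/\sqrt\varkappa\in(\pi m^2,\pi\mu)$. Rounding it off near its first zero, we get a smooth nonincreasing function $k_0\ge0$, supported in $[0,\rho_1]$ with $\rho_1<2\sqrt\mu$, such that
\[k_0(0)=m,\qquad(k_0^2)'\ge-\varkappa\rho/2,\qquad a:=2\int_0^\infty k_0\in(\pi m^2,\pi\mu).\]
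Fix $\rho_2\in(\rho_1,2\sqrt\mu)$, and note that $\rho_2<3$.

\smallskip
\noindent\underline{2. The outer region.} We construct smooth functions $Z,G$ of $\rho$ such that:
\begin{itemize}
\item on $[0,\rho_2]$, $Z=z_1\rho$ with $z_1>0$, and $G=0$;
\item $Z'>0$ and $(G')^2<\rho ZZ'$ for $\rho>0$;
\item $g_0:=\mu+G-(\rho^2+Z^2)/4$ is positive;
\item $Z=\rho$ and $g_0=\rho^{-2}$ for $\rho\ge L$.
\end{itemize}
Use the variable $A=\rho^2/4$, and put $A_2=\rho_2^2/4<\mu$. For smooth functions $\mathsf n>0$ and $0\le\mathsf t<1$, define
\[Z^2/4=\int_0^A\mathsf n,\qquad G=2\int_0^A\mathsf t\sqrt{\mathsf n}.\]
The second property is then automatic, and
\[-\frac{dg_0}{dA}=(1-\sqrt{\mathsf n})^2+2(1-\mathsf t)\sqrt{\mathsf n}>0 .\]
Take $\mathsf n=z_1^2$ and $\mathsf t=0$ on $[0,A_2]$. Take $\mathsf n=1$ and $\mathsf t=1-1/(8A^2)$ for large $A$. It remains to arrange that $\int_0^\infty(\mathsf n-1)=0$ and that the total decrease of $g_0$ equals $\mu$.

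Let $\mathsf n$ and $\mathsf t$ come close to $1$ immediately after $A_2$. Satisfy the first condition by taking $\mathsf n=1+O(1/N)$ on an interval of large length $N$. On that interval $\int(1-\sqrt{\mathsf n})^2=O(1/N)$. So, with $z_1$ small, the total decrease can be made as close to $A_2$ as we like. We then lower $\mathsf t$ on a long compact interval until it equals $\mu$.

\smallskip
\noindent\underline{3. The weight.} Let $\zeta(\rho)$ be a cutoff equal to $1$ near $0$ and supported where $k_0\ge m/2$. Let $\psi(r)$ increase from $0$ on $[0,r_0/2]$ to $1$ on $[r_0,\infty)$, where $r_0\ge6/m$. Define
\[k_1(r)=\psi(r)\Big(k_0(br)-\frac{3\zeta(br)}{2r}\Big)\in[0,m],\qquad W(r)=\frac{Z(\rho)}\rho\exp\Big(-2\int_r^\infty k_1\Big).\]
Property (1) follows directly, using $k_0=m+O(\rho^2)$. Property (2) follows from $\rho W\le Z$.

\smallskip
\noindent\underline{4. Positivity.} For a smooth radial function $h$ with compact support in $(0,\infty)$, integration by parts gives
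\[\int2Y'|\pa_rz|^2=\int2Y'|\pa_rz+hz|^2+\Big(\frac2r(rY'h)'-2Y'h^2\Big)|z|^2 .\]
Write $Y'=2kY$. Wherever $h=k+\frac1{2r}$, direct differentiation shows that
\begin{equation}\label{Ric}
\frac2r(rY'h)'-2Y'h^2-\frac12\Delta\Big(Y'+\frac Yr\Big)=Y\Big(2kk'-k''-\frac1{2r^3}\Big).
\end{equation}
For $\rho\le\rho_2$ we have $k=k_1+\frac1{2r}$, $Y'\ge W$ and $G=0$. Take $h=\psi\cdot(k+\frac1{2r})$, cut off between $\rho=\rho_1$ and $\rho=\rho_2$. Let $\mathcal W$ be the resulting coefficient of $|z|^2$ in $\cQ_W$. For $r\le r_0$ we have $\mathcal W=O(W_0)$. For $r\ge r_0$ and $\rho\le\rho_1$,
\[\mathcal W/Y=2kk'-k''+\tfrac12b^2r+O(r^{-3}).\]

Where $\zeta=1$ we have $k=k_0(br)-1/r$. Since $k_0'\le0$ and $k_0\ge m/2$ there,
\[\mathcal W/Y\ge mr^{-2}-Cr^{-3}+b^2\big(\tfrac{1-\varkappa}2r-C\big)\ge\tfrac m2r^{-2},\]
provided $r_0$ is large. On the rest of $\{\rho\le\rho_1\}$ we have $\rho\gtrsim1$, and
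\[\mathcal W/Y=b\big((k_0^2)'+\rho/2\big)+O(b^2)\gtrsim b .\]
On $[\rho_1,\rho_2]$ we have $\mathcal W=z_1\rho^2/2+O(b^2)$. Since $h$ is bounded, the region $\rho\le\rho_2$ controls its part of $\cD(f)$, up to $CW_0\int_{r\le r_0}|f|^2$.

For $\rho_2\le\rho\le L$, the integrand of $\cQ_W$ is
\[2Z'|\pa_rz|^2+2(Z/\rho)|\nabla_\perp z|^2-2G'p_r(z)+\big(\tfrac12\rho Z+O(b^2)\big)|z|^2 .\]
This is uniformly positive definite, because $(G')^2<\rho ZZ'$. For $\rho\ge L\ge4$, the expression \eqref{far} is at least $|\nabla f|^2+\rho^{-2}|f|^2$. This proves \eqref{Carl}.
\end{proof}

\section{Verification of the spectral conditions}\label{appB}

\begin{proof}[Proof of Theorem \ref{thm2}]
In this appendix $Q$ and $L_\pm$ refer to $K=1$. The ground state $Q$ is radial and unique, $Q'/Q\to-1$ at infinity, and (H1) holds \cite{Kw,We2}.

\smallskip
\noindent\underline{1. Condition (H2) for $K=1$.} A nonzero real $L^2$ solution of \eqref{eig} has $f+ig\in\Sigma$. By Lemma \ref{lemcoer},
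\[c\big(\|f\|_2^2+\|g\|_2^2\big)\le(L_+f,f)+(L_-g,g)=-2\omega(f,g),\]
so $\omega\ge c$. Fix $m_0\in(\sqrt{1-c},1)$, and suppose that $e^{m_0r}f,\,e^{m_0r}g\in L^2$. The same is then true of their gradients. We may assume that $f,g$ are multiples of a single real angular harmonic of order $l$, and we identify them with their radial profiles.

The functions $f\pm g$ solve an ODE system whose limit at infinity is
\[(f\pm g)''=(1\pm\omega)(f\pm g).\]
Its only characteristic root with real part at most $-m_0$ is the simple root $-k$, where $k=\sqrt{1+\omega}>1$. By the Perron--Hartman--Wintner theorem \cite[Ch.~X, \S11]{Ha}, a nonzero solution of an asymptotically constant linear system has an exponential rate equal to the real part of a root, and its direction approaches the corresponding spectral subspace. So, up to a common sign, $f,g>0$ for large $r$, and $f'/f\to-k$.

Suppose $l\ge1$. Let $r_1$ be the largest positive zero of $fg$, or $0$ if there is none. One of the two functions, restricted to $r>r_1$, belongs to $H^1$, and it is orthogonal to $Q$. Testing its equation with it, Lemma \ref{lemcoer} gives $0\le-\omega\int_{r>r_1}fg<0$, a contradiction.

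Suppose $l=0$. Since $(f,Q)=0$, we can define a smooth even function $\phi$ by
\[r^2Q^2\phi=\int_0^rQf\,t\,dt=-\int_r^\infty Qf\,t\,dt .\]
Then $f=rQ\phi'+2\phi\Lambda Q$. The equation $L_-g=-\omega f$ becomes $(g/Q)'=\omega r\phi$. As $r\to\infty$,
\[\frac{rQ\phi}f\to-\frac1{k+1}<0,\qquad\frac{rQ\phi'}f\to\frac{k-1}{k+1}>0 .\]
Let $r_1\ge0$ be the largest zero of $\phi'$, and put $\phi_1=\phi(r_1)$. Then $\phi_1<\phi<0$ on $(r_1,\infty)$. The function $\tilde f=(f-2\phi_1\Lambda Q)\mathbf 1_{r>r_1}$ vanishes at $r_1$, so it lies in $H^1$. For $r>r_1$,
\[rQ\tilde f=\big(r^2Q^2(\phi-\phi_1)\big)',\qquad L_+\tilde f=-\omega g+4\phi_1Q .\]
In particular $\tilde f\perp Q$. By Lemma \ref{lemcoer} and an integration by parts,
\[0\le(L_+\tilde f,\tilde f)=-\omega(g,\tilde f)=2\pi\omega^2\int_{r_1}^\infty r^3Q^2\phi\,(\phi-\phi_1)\,dr<0 .\]
This contradiction proves (H2) for $K=1$.

\smallskip
\noindent\underline{2. Continuation of $Q$ and of (H1).} Let $\sigma_j$ be admissible symbols, bounded in $W^{1,1}(\mathbb S^1)$ and converging to $1$ in $L^1(\mathbb S^1)$. It suffices to prove the conclusions for large $j$. Fix $m_0<m<m_1<q<1$.

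If $f,g$ are bounded in $H^{k+1}$, then $fg$ is bounded in $L^1\cap H^{k+1/2}$. Splitting into low and high frequencies gives
\begin{equation}\label{unif}
\|(K_j-1)(fg)\|_{H^k}\le o(1)\|f\|_{H^{k+1}}\|g\|_{H^{k+1}}\qquad(j\to\infty).
\end{equation}
Hence the maps $f\mapsto(1-\Delta)f-(K_jf^2)f$, from $\cY^{10}_q$ to $\cY^8_q$, converge in $C^1$ on bounded sets. The inverse function theorem gives real even solutions $Q_j\to Q$ of \eqref{GS}.

By \eqref{unif}, $L_\pm^j\to L_\pm$ in norm as operators $H^1\to H^{-1}$. So for large $j$, $0$ is the lowest eigenvalue of $L_-^j$, and $Q_j>0$. Also $L_+^j$ has one eigenvalue near the negative eigenvalue of $L_+$ and two near $0$, and the rest of its spectrum is positive. Since $L_+^j\nabla Q_j=0$, (H1) holds. Moreover $\eta_j\to\eta$ in $L^2$.

\smallskip
\noindent\underline{3. Condition (H2) with exponent $m_1$.} Let $V_j=K_jQ_j^2$ and $h_j=y\cdot\nabla Q_j^2$, so that $r\pa_rV_j=K_jh_j$. The $W^{1,1}$ bound implies that $\nabla(\sigma_j\hat h_j)$ is bounded in $L^1(\RR^2)$. Therefore
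\[|\pa_rV_j|\le C\la r\ra^{-2}\quad\text{uniformly in }j .\]
Choose a weight $Y$ that is linear near $0$ and satisfies $Y'\ge Y/r>0$, with $Y'=2kY$ and $k=m-N/r$ for large $r$. The right side of \eqref{Ric} is then $Y(2mNr^{-2}+O(r^{-3}))$. For large fixed $N$ it dominates $Y|\pa_rV_j|$ at large $r$.

Suppose that, along a subsequence, \eqref{eig} for $K_j$ has real solutions $(f_j,g_j,\omega_j)$ with $e^{m_1r}f_j,\,e^{m_1r}g_j\in L^2$ and $\|f_j\|_2^2+\|g_j\|_2^2=1$. By elliptic regularity $f_j,g_j\in\cY^2_{m_1}$. The function $w=f_j\cos\omega_js+ig_j\sin\omega_js$ is a periodic solution of
\[w_s=i(\Delta-1+V_j)w+2iQ_jK_j(Q_jw_1).\]
We use \eqref{Mor} and \eqref{Ric}; the integrations by parts are justified because $m<m_1$. Since $Q_j\lesssim e^{-qr}$, the source term is handled by Young's inequality. We obtain, uniformly in $j$,
\[\frac d{ds}\int Yp_r(w)\ge c\int\frac Y{r\la r\ra}\big(|\nabla w|^2+|w|^2\big)-C\|w\|_2^2 .\]
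Averaging over a period shows that $f_j,g_j$ are bounded in $\cY^1_{m_0}$. Hence $\omega_j=-(L^j_+f_j,g_j)-(L^j_-g_j,f_j)$ is bounded too.

A subsequence converges in $L^2$ to a nonzero pair $f,g\in\cY^1_{m_0}$, which solves \eqref{eig} for $K=1$ and some $\omega\ge0$. Step 1 excludes $\omega>0$. If $\omega=0$, then $f+ig\in\Sigma\cap\ker\cH$, which is trivial by Lemma \ref{lemcoer}. This proves (H2) for large $j$.

\smallskip
\noindent\underline{4. Ground states.} Let $\tilde Q_j$ be a ground state for $K_j$, and let $C_j$ be the optimal constant in the corresponding inequality. The Pohozaev identities give $\|\tilde Q_j\|_2^2=\|\nabla\tilde Q_j\|_2^2=2/C_j$. By \eqref{unif}, $C_j$ converges to the classical Gagliardo--Nirenberg constant, and $\tilde Q_j$ is an optimizing sequence for that inequality.

By the variational characterization of $Q$ \cite{We1,Kw}, $\tilde Q_j\to Q$ in $H^1$ after translations. These can be chosen so that $\tilde Q_j\perp\nabla Q$. The difference $h=\tilde Q_j-Q_j$ is then orthogonal to $\ker L_+$. Subtracting the two equations and using \eqref{unif}, we get $\|L_+h\|_{H^{-1}}\le o(1)\|h\|_{H^1}$. Thus $h=0$ for large $j$.
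\end{proof}

\end{document}
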